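\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sTor}{\mathcal{T}or}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}
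\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Noncommutative resolutions and rational singularities in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a noetherian normal domain has a noncommutative resolution, then the structure sheaf of every resolution of its singularities has no higher cohomology. Such a ring therefore has rational singularities if it is essentially of finite type over a field of characteristic zero, or if it is Cohen--Macaulay of any characteristic. This answers a question of Dao, Iyama, Takahashi and Vial.
\end{abstract}
\maketitle

\section{Introduction and background}

Our goal is to prove the theorem below, in which the characteristic may be zero, positive or mixed.

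\medskip
\noindent\textsc{Theorem \ref{Main}.}
{\it Let $R$ be a noetherian normal domain with a noncommutative resolution. Let $Y\to\Spec R$ be a proper birational morphism with $Y$ integral.
\begin{itemize}
\item[(i)] There is a proper birational morphism $Y'\to Y$ such that $H^i(Y,\O_Y)\to H^i(Y',\O_{Y'})$ is zero for all $i>0$.
\item[(ii)] If $Y$ is regular, then $H^i(Y,\O_Y)=0$ for all $i>0$.
\end{itemize}}
\medskip

A noncommutative resolution of $R$ is a ring of finite global dimension of the form $\End_R(M)$, where $M$ is a finitely generated faithful $R$-module. Neither $M$ nor $\End_R(M)$ is required to satisfy a depth condition. Part (ii) is the vanishing that appears in the definition of rational singularities. Part (i) replaces it when no resolution of singularities is known to exist.

The proof applies to more general algebras; see Theorem \ref{General}. For example, over a field of characteristic zero, a normal domain essentially of finite type has rational singularities as soon as it has \emph{any} faithful module-finite algebra of finite global dimension.

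Van den Bergh introduced noncommutative crepant resolutions in \cite{VdB}. Stafford and Van den Bergh then showed that, in characteristic zero, the centre of a homologically homogeneous algebra that is finite over its affine centre has rational singularities \cite{SV}. This covers Gorenstein rings with a noncommutative crepant resolution. Ingalls and Yasuda proved that the centre, with its ramification divisor, is Kawamata log terminal when the algebra is prime, maximal Cohen--Macaulay, and of global dimension equal to the dimension of the centre \cite{IY}. In both results the algebra is Cohen--Macaulay.

Many resolutions that occur in practice are not of this kind. Examples arise from rings of finite Cohen--Macaulay type \cite{Leu} and from quotients by reductive groups \cite{SpV}. Dao, Iyama, Takahashi and Vial introduced the general notion used here and asked whether it forces rational singularities \cite{DITV}. Using Grothendieck groups, they obtained positive answers for surfaces and for a class of graded Cohen--Macaulay singularities in characteristic zero.

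Outside characteristic zero there is a further difficulty: Grauert--Riemenschneider vanishing fails. Even for an excellent regular ring, where one can take $M=R$, the vanishing in part (ii) is a theorem of Chatzistamatiou and R\"ulling \cite{CR11, CR15}. For recent work on rationality of Cohen--Macaulay singularities in this setting, see \cite{BKR}.

We compute the trace of a cohomology class acting on a certain perfect complex in two ways. One computation gives zero, and the other gives back the class. The second computation is modelled on \cite{CR11}, where a correspondence is written as the diagonal plus a degenerate part that acts trivially. We use perfect complexes in place of algebraic cycles, which allows the intermediate ring to be noncommutative. Flattening takes the place of resolution of singularities, as it does in the work of Kerz and Strunk on negative $K$-groups \cite{KS}.

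\section{Preliminaries}

Throughout, $R$ is a commutative noetherian domain with fraction field $K$. A \emph{modification} of an integral scheme is a proper birational morphism to it from an integral scheme. A \emph{resolution} is a modification with regular source.

We first recall traces. Let $(Z,\O)$ be a ringed space. A complex of $\O$-modules is \emph{perfect} if it is locally quasi-isomorphic to a bounded complex of finite locally free modules. For such a complex $E$, evaluation gives a morphism
\[
\bR\sHom(E,E)\simeq E^\vee\otimes^{\mathbf L}E\longrightarrow\O,
\]
and hence maps $\tr:\Hom_{D(Z)}(E,E[i])\to H^i(Z,\O)$.

\begin{proposition}[{\cite[V.3.7]{Ill}}]\label{Traces}
Let $E$ be perfect.
\begin{itemize}
\item[(a)] The trace of $u:E\to E[i]$ depends only on the isomorphism class of the pair $(E,u)$ in $D(Z)$.
\item[(b)] If $E$ is a bounded complex of finite locally free modules, $i\neq0$, and $u:E\to E[i]$ is a map of complexes, then $\tr(u)=0$.
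\item[(c)] If $E$ has constant rank $r$ and $\xi\in H^i(Z,\O)$, then $\tr(\xi\otimes\mathrm{id}_E)=r\xi$.
\item[(d)] Let $u:E\to E[i]$ be a map of complexes, and let $E'\subset E$ be a perfect subcomplex with $u(E')\subset E'[i]$. Then $\tr(u)$ is the sum of the traces of the induced maps on $E'$ and $E/E'$.
\end{itemize}
\end{proposition}

Parts (a)--(c) follow from the definition. In (b), the trace is induced by a map of complexes $\sHom^\bullet(E,E)\to\O$, and $u$ is a global cocycle of nonzero degree. Part (d) is the additivity of traces in the filtered derived category \cite[V.3.7.7]{Ill}. A morphism of distinguished triangles would not suffice for (d), so we will always work with maps of complexes.

We also need two facts about flatness. Write $A[y]$ for $A[y_0,\dots,y_s]$. The first fact is flattening by blow-up, applied on an affine chart containing the centre of a valuation.

\begin{theorem}[{\cite[I.5.2.2]{RG}}]\label{Flatten}
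Let $A$ be a noetherian domain, $N$ a finitely generated $A[y]$-module, and $V\supset A$ a valuation ring of the fraction field of $A$. There is a finitely generated $A$-subalgebra $A'\subset V$ such that the quotient of $N\otimes_AA'$ by its $A'$-torsion is flat over $A'$.
\end{theorem}

\begin{theorem}[{\cite[11.2.6]{EGA}}]\label{Spread}
Let $A_\infty$ be a filtered colimit of $A$-algebras $A_\lambda$, and let $N$ be a finitely presented $A[y]$-module. If $N\otimes_AA_\infty$ is flat over $A_\infty$, then $N\otimes_AA_\lambda$ is flat over $A_\lambda$ for some $\lambda$.
\end{theorem}

\section{Noncommutative resolutions}

A \emph{finite $R$-algebra} is a ring $\Lambda$ with a homomorphism from $R$ to its centre that makes it a finitely generated $R$-module. It is left and right noetherian. We put $\Lambda_K=\Lambda\otimes_RK$.

\begin{definition}[\cite{DITV}]
A \emph{noncommutative resolution} of $R$ is an algebra $\End_R(M)$ of finite global dimension, where $M$ is a finitely generated faithful $R$-module.
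\end{definition}

Apart from finite global dimension, only the following invariant of the algebra will matter.

\begin{definition}\label{Degree}
The \emph{degree} $\deg\Lambda$ of a finite $R$-algebra is the greatest common divisor of the integers $\dim_K(eW)$. Here $e$ runs over the idempotents of $\Lambda_K$, and $W$ runs over the finitely generated left $\Lambda_K$-modules.
\end{definition}

\begin{lemma}\label{DegreeOne}
A faithful finite $R$-algebra has nonzero degree. A noncommutative resolution has degree one.
\end{lemma}
\begin{proof}
For the first claim, take $e=1$ and $W=\Lambda_K\neq0$. For the second, $W=M\otimes_RK$ is nonzero and $\Lambda_K=\End_K(W)$. Take $e$ to be a projection of rank one.
\end{proof}

\begin{remark}\label{Examples}
Here are three sources of examples.
\begin{itemize}
\item[(i)] Let $R$ be a complete Cohen--Macaulay local ring of dimension at least two. Suppose that it has \emph{finite Cohen--Macaulay type}, that is, finitely many indecomposable maximal Cohen--Macaulay modules up to isomorphism. Then $R$ is regular on the punctured spectrum \cite{Aus}, so it is a normal domain. The direct sum of the indecomposables gives a noncommutative resolution \cite{Leu}.
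\item[(ii)] An $R$-order in a central simple $K$-algebra of index $r$ has degree $r^2$.
\item[(iii)] The degree of a finite commutative extension domain of $R$ is the degree of the extension of fraction fields.
\end{itemize}
\end{remark}

\section{The Zariski--Riemann space}

From now on, $Z$ denotes the set of valuation rings $V$ of $K$ that contain $R$. It has a topology with basis the sets $Z(A)=\{V: A\subset V\}$, where $A\subset K$ is a finitely generated $R$-algebra. Its structure sheaf $\O$ is the subsheaf of the constant sheaf $K$ whose stalk at $V$ is $V$.

The space $Z$ is quasi-compact. Every modification $Y$ of $\Spec R$ receives a morphism $\rho:Z\to Y$, and $Z$ is the inverse limit of these modifications; see \cite[VI, \S17]{ZS}. Blow-ups of nonzero ideals of $R$ are cofinal among them, by Chow's lemma. By \cite[Tag 0A37]{Stacks},
\begin{equation}\label{Colimit}
H^i(Z,\O)=\varinjlim_Y H^i(Y,\O_Y).
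\end{equation}
Also, $H^0(Z,\O)$ is the integral closure of $R$ in $K$.

Several facts about valuation rings carry over to $Z$, since an identity involving finitely many elements of a stalk holds on a neighbourhood. We will use the following.
\begin{itemize}
\item A finitely generated $\O$-submodule of a constant sheaf of $K$-vector spaces is locally free.
\item Finite sums and finite intersections of invertible $\O$-submodules of $K$ are invertible.
\item A matrix over $\O$ can be diagonalized locally by row and column operations. Hence a finitely presented $\O$-module is perfect.
\end{itemize}

\begin{definition}
We call $R$ \emph{valuatively acyclic} if $R\to\bR\Gamma(Z,\O)$ is a quasi-isomorphism.
\end{definition}

To compare this with rationality, we use the familiar fact that the trace splits off the scalar endomorphisms of a perfect complex of invertible rank.

\begin{lemma}\label{Inject}
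If $Y\to\Spec R$ is a resolution, then $H^i(Y,\O_Y)\to H^i(Z,\O)$ is injective for every $i$.
\end{lemma}
\begin{proof}
Let $\eta$ be in the kernel. By \eqref{Colimit}, there is a modification $g:Y'\to Y$ with $g^*\eta=0$. Since $Y$ is regular, $E=\bR g_*\O_{Y'}$ is perfect, and it has rank one. The projection formula identifies $\eta\otimes\mathrm{id}_E$ with $\bR g_*(g^*\eta)=0$. Proposition \ref{Traces}(c) gives $\eta=0$.
\end{proof}

Recall from \cite{LT} that an analytically unramified, normal, Cohen--Macaulay local ring $(R,\fm)$ of dimension $d$ is \emph{pseudo-rational} if
\[
H^d_\fm(R)\longrightarrow H^d_{\pi^{-1}(\fm)}(Y,\O_Y)
\]
is injective for every normal modification $\pi:Y\to\Spec R$.

\begin{proposition}\label{Consequences}
Let $R$ be valuatively acyclic, and let $\pi:Y\to X=\Spec R$ be a modification.
\begin{itemize}
\item[(a)] Some modification $Y'\to Y$ kills $H^i(Y,\O_Y)$ for all $i>0$.
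\item[(b)] The map $R\to\bR\Gamma(Y,\O_Y)$ has a left inverse in $D(R)$. In particular, $R$ is pseudo-rational if it is local, Cohen--Macaulay and analytically unramified.
\item[(c)] If $Y$ is regular, then $\bR\pi_*\O_Y\simeq\O_X$.
\item[(d)] If $Y$ is regular and $R$ is Cohen--Macaulay with a dualizing complex, then $\bR\pi_*\omega_Y\simeq\omega_X$.
\end{itemize}
\end{proposition}
\begin{proof}
Part (a) follows from \eqref{Colimit}, because $\bigoplus_iH^i(Y,\O_Y)$ is a finitely generated $R$-module. In (b), the left inverse is pullback to $Z$, and the last assertion follows by applying $H^d_\fm$. Part (c) follows from Lemma \ref{Inject} and the normality of $R$. Part (d) is its Grothendieck dual.
\end{proof}

\section{Graded modules on the Zariski--Riemann space}

Let $\O[y]=\O[y_0,\dots,y_s]$, with its standard grading. We call a sheaf of graded $\O[y]$-modules \emph{coherent} if it is locally finitely presented. The first lemma is a well-known consequence of flattening, and we include the argument.

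\begin{lemma}\label{Coherent}
Kernels, images and cokernels of graded maps between coherent graded $\O[y]$-modules are coherent.
\end{lemma}
\begin{proof}
It suffices to show that the kernel of a map $\phi:\O[y]^a\to\O[y]^b$, defined near $V\in Z$, is finitely generated near $V$. Choose a finitely generated $R$-algebra $A\subset V$ such that the entries of $\phi$ lie in $A[y]$. Consider the exact sequence
\[
0\to N_1\to A[y]^a\to N\to0,
\]
where $N\subset A[y]^b$ is the image. Enlarging $A$ to $A'$ replaces $N$ by $N\otimes_AA'$ modulo torsion. So by Theorem \ref{Flatten} we may assume that $N$ is flat over $A$.

For $V'\in Z(A)$, the sequence stays exact after tensoring with $V'$. The module $N\otimes_AV'$ is torsion-free, so it embeds in $V'[y]^b$. Thus $N_1$ generates $\ker\phi$ on $Z(A)$.
\end{proof}

For a graded module $G$ over $\O[y]$ or over $R[y]$, let $C(G)$ be the \v Cech complex with terms
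\[
C^a(G)=\bigoplus_{j_0<\dots<j_a}\bigl(G[(y_{j_0}\cdots y_{j_a})^{-1}]\bigr)_0,\qquad 0\le a\le s.
\]
Each $C^a$ is an exact functor.

\begin{lemma}\label{Serre}
Let $G$ be a coherent graded $\O[y]$-module. Then $C(G)$ is a perfect complex of $\O$-modules. For $n\gg0$, the natural map $G_n\to C(G(n))$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
This is Serre's argument. By Lemma \ref{Coherent}, $G$ locally has a partial resolution, of any prescribed length, by finite sums of modules $\O[y](-l)$. The cohomology sheaves of $C(\O[y](n))$ are finite free. For $n\geq0$ the only one is $\O[y]_n$, in degree zero.

Since $C$ has length $s$, a partial resolution of length $s+2$ computes the cohomology of $C(G(n))$. These cohomology sheaves are therefore finitely presented, so $C(G)$ is perfect. The same computation gives the second assertion locally. It holds globally because $Z$ is quasi-compact.
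\end{proof}

We say that $G$ is \emph{torsion} if $G\otimes_RK=0$. A finitely presented torsion module over a valuation ring $V$ is a finite direct sum of modules $V/bV$, with each $b$ a nonzero nonunit. We call these elements $b$, taken up to units, its \emph{elementary divisors}. The elementary divisors of a graded module are those of all its graded pieces.

\begin{lemma}\label{Finite}
If $G$ is coherent and torsion, then each stalk $G_V$ has only finitely many elementary divisors.
\end{lemma}
\begin{proof}
We first show that a nonzero, finitely presented, torsion graded $V[y]$-module $H$ has an elementary divisor that divides all the others. Let $r_n$ be the minimal number of generators of $H_n$. If $r_n>0$, the Fitting ideal $\Fit_{r_n-1}(H_n)$ is generated by the elementary divisors of $H_n$. Now $H$ is obtained by base change from a graded module over $A[y]$, for some noetherian subring $A\subset V$. So the sum of all these Fitting ideals is extended from $A$, and is finitely generated. Since $V$ is a valuation ring, it is generated by a single elementary divisor.

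By Lemma \ref{Coherent}, this applies to every nonzero module $gG_V$ with $g\in V$. Its elementary divisors are the quotients $b/g$, where $b$ is an elementary divisor of $G_V$ that does not divide $g$. Put $g_0=1$. As long as $g_jG_V\neq0$, there is therefore an elementary divisor $g_{j+1}$ of $G_V$ of least valuation among those that do not divide $g_j$.

Let $\fm_V$ be the maximal ideal of $V$, and let $N_j$ be the image of $\ker(g_j:G_V\to G_V)$ in $G_V/\fm_VG_V$. In each degree, $N_j$ is spanned by the generators of the summands $V/bV$ with $b\mid g_j$. So the $N_j$ form a strictly increasing chain of submodules of a finitely generated $(V/\fm_V)[y]$-module. The process must stop, say with $g_tG_V=0$. The elementary divisors are then $g_1,\dots,g_t$.
\end{proof}

We now assemble these stalkwise statements into a filtration defined on all of $Z$.

\begin{proposition}\label{Filtration}
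Let $G$ be coherent and torsion. There are invertible ideals
\[
\O=\cI_1\supset\cI_2\supset\dots\supset\cI_r
\]
with $\cI_rG=0$ and with the following property. For each $k<r$, every graded piece of $\cI_kG/\cI_{k+1}G$ is finite locally free over $\O/\cI_{k+1}\cI_k^{-1}$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} \emph{The elementary divisors at one point account for those at nearby points.}

Fix $V$ and take $g_0,\dots,g_t$ as in the last proof. Put $h_j=g_{j+1}/g_j$. Near $V$, the $h_j$ are sections of $\O$, and $g_tG=0$.

The stalk at $V$ of the coherent module $g_jG/g_{j+1}G$ is free over $V/h_jV$ in every degree. The ring $V/h_jV$ is the filtered colimit of the rings $A/h_jA$, where $A\subset V$ runs over the finitely generated $R$-algebras containing $h_j$. By Theorem \ref{Spread}, there is a neighbourhood $U$ of $V$ on which each $g_jG/g_{j+1}G$ is flat over $\O/h_j\O$.

Let $V'\in U$, and let $b$ be an elementary divisor of $G_{V'}$. Since $b\mid g_t$ and $b\nmid g_0$, there is a $j$ with $b\nmid g_j$ and $b\mid g_{j+1}$. Then $V'/(b/g_j)V'$ is a nonzero direct summand of the stalk of $g_jG/g_{j+1}G$. It is flat and finitely presented over the local ring $V'/h_jV'$, hence free. This forces $bV'=g_{j+1}V'$.

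\smallskip
\textbf{Step 2.} \emph{We sort finitely many global ideals into a chain.}

Cover $Z$ by finitely many such sets $U$. Let $\cJ_1,\dots,\cJ_r$ be the invertible ideals $\O\cap g\O$, where $g\in K^\times$ runs over all the elements $g_j$ that occur. At every point $V'$, their stalks include the unit ideal, an ideal that kills $G_{V'}$, and the ideal generated by each elementary divisor of $G_{V'}$. Define
\[
\cI_k=\sum_{S\subset\{1,\dots,r\},\ |S|=k}\ \bigcap_{l\in S}\cJ_l .
\]
This is an invertible ideal. Its stalk at $V'$ is the $k$th largest of the stalks of the $\cJ_l$, counted with multiplicity. Hence the $\cI_k$ decrease, $\cI_1=\O$, and $\cI_rG=0$.

Let $a$ and $a'$ generate the stalks of $\cI_k$ and $\cI_{k+1}$ at $V'$. Each elementary divisor $b$ of $G_{V'}$ satisfies $b\mid a$ or $a'\mid b$. Accordingly, $a(V'/bV')/a'(V'/bV')$ is zero or is isomorphic to $V'/(a'/a)V'$. Thus each graded piece of $\cI_kG/\cI_{k+1}G$ has free stalks over $\O/\cI_{k+1}\cI_k^{-1}$. It is finitely presented by Lemma \ref{Coherent}, so it is locally free.
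\end{proof}

\section{The main theorem and traces of cohomology classes}

\begin{theorem}\label{Main}
Let $R$ be a noetherian normal domain with a noncommutative resolution. Let $Y\to\Spec R$ be a proper birational morphism with $Y$ integral.
\begin{itemize}
\item[(i)] There is a proper birational morphism $Y'\to Y$ such that $H^i(Y,\O_Y)\to H^i(Y',\O_{Y'})$ is zero for all $i>0$.
\item[(ii)] If $Y$ is regular, then $H^i(Y,\O_Y)=0$ for all $i>0$.
\end{itemize}
\end{theorem}

We will deduce this from a statement about arbitrary finite algebras.

\begin{theorem}\label{General}
Let $R$ be a noetherian domain, and let $\Lambda$ be a finite $R$-algebra of finite global dimension. Then $\deg\Lambda$ annihilates $H^i(Z,\O)$ for all $i>0$. In particular, if $R$ is normal and $\deg\Lambda$ is invertible in $R$, then $R$ is valuatively acyclic.
\end{theorem}

The argument has three steps. Start with a class $\eta\in H^i(Y,\O_Y)$, where $i>0$ and $Y$ is a blow-up of $\Spec R$.
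\begin{itemize}
\item[(i)] The class $\eta$ acts on the direct image to $Z$ of any coherent sheaf on $Z\times_RY$. We show in Proposition \ref{Torsion} that this action has trace zero when the sheaf is torsion.
\item[(ii)] For a vector bundle of rank $m$ on the graph of $\rho:Z\to Y$, the trace is $m\rho^*\eta$. This is Lemma \ref{Graph}.
\item[(iii)] From $\Lambda$ we build a bounded complex that agrees with such a bundle up to torsion. Its direct image is induced from a perfect complex over the \emph{ring} $\Lambda$. There the action of $\eta$ is represented by a map of complexes of projective modules, so its trace is zero.
\end{itemize}
We will represent sheaves on $Z\times_RY$ by graded modules. We first record some consequences of the theorem.

\begin{corollary}\label{CharZero}
Let $R$ be a normal domain essentially of finite type over a field of characteristic zero. If $R$ has a faithful finite algebra of finite global dimension, then $R$ has rational singularities. In particular, $R$ is Cohen--Macaulay.
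\end{corollary}
\begin{proof}
The degree is nonzero by Lemma \ref{DegreeOne}. Apply Theorem \ref{General} and Proposition \ref{Consequences}(c) to a resolution. For the last assertion, see \cite[Theorem 5.10]{KM}.
\end{proof}

\begin{corollary}\label{CM}
Let $R$ be an excellent, normal, Cohen--Macaulay local domain with a dualizing complex. If $R$ has a noncommutative resolution, then $R$ is pseudo-rational, and every resolution $\pi:Y\to\Spec R$ satisfies
\[
R^i\pi_*\O_Y=R^i\pi_*\omega_Y=0\qquad\text{for all }i>0.
\]
This applies to every complete Cohen--Macaulay local ring of finite Cohen--Macaulay type and dimension at least two.
\end{corollary}
\begin{proof}
Combine Lemma \ref{DegreeOne}, Theorem \ref{General}, Proposition \ref{Consequences} and Remark \ref{Examples}(i).
\end{proof}

\begin{remark}\label{Sharp}
The hypothesis on the degree is needed in every characteristic $p>0$. Let
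\[
R=\mathbb F_p[[x,y,z]]/(z^p-x^{2p+1}-y^{2p+1}).
\]
This is a surface with an isolated hypersurface singularity, so it is normal. The regular ring $\mathbb F_p[[x^{1/p},y^{1/p}]]$ is a finite $R$-algebra of degree $p$. The element $z$ is integral over $(x,y)^2$ but does not lie in $(x,y)$. So $R$ is not pseudo-rational, by \cite[Theorem 2.1]{LT}, and therefore it is not valuatively acyclic.
\end{remark}

We now fix notation for the rest of the proof. Let $I\subset R$ be an ideal generated by nonzero elements $a_0,\dots,a_s$. Write
\[
T=\bigoplus_{n\geq0}I^n=R[y]/J,\qquad Y=\Proj T,
\]
where $y_j$ maps to $a_j\in T_1$. Fix $i>0$ and $\eta\in H^i(Y,\O_Y)$, and choose a cocycle $c\in C^i(T)$ that represents $\eta$.

For any graded module $G$ that is killed by $J$, the cup product
\[
(c\cup g)_{j_0\dots j_{i+a}}=c_{j_0\dots j_i}\,g_{j_i\dots j_{i+a}}
\]
defines a map of complexes $c_G:C(G)\to C(G)[i]$. It commutes with every map induced by a homomorphism of graded modules.

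\begin{definition}
Let $\cC$ be the category of coherent graded $\O[y]$-modules killed by $J$. For $G\in\cC$, set
\[
\tau(G)=\tr(c_G)\in H^i(Z,\O).
\]
\end{definition}

The category $\cC$ is abelian by Lemma \ref{Coherent}, and $\tau(G)$ is defined by Lemma \ref{Serre}.

\begin{lemma}\label{Additive}
The function $\tau$ is additive on short exact sequences in $\cC$. If $\tau(G(n))=0$ for all $n\gg0$, then $\tau(G)=0$.
\end{lemma}
\begin{proof}
Additivity follows from the exactness of $C$ and Proposition \ref{Traces}(d). For $n>0$, consider the Koszul complex on $y_0^n,\dots,y_s^n$:
\[
0\to G\to G(n)^{s+1}\to\dots\to G((s+1)n)\to0.
\]
Each of its cohomology modules $H$ is killed by all the $y_j^n$, so $C(H)=0$ and $\tau(H)=0$. Additivity gives
\[
\tau(G)=\sum_{k=1}^{s+1}(-1)^{k-1}\binom{s+1}{k}\tau(G(kn)).\qedhere
\]
\end{proof}

\section{Proof of the main theorem}

We begin with the contribution of torsion modules. An arbitrary endomorphism of positive degree of a torsion complex can have nonzero trace. Proposition \ref{Filtration} lets us reduce to endomorphisms of a vector bundle on a Cartier divisor that are linear over the structure sheaf of that divisor.

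\begin{proposition}\label{Torsion}
If $G\in\cC$ is torsion, then $\tau(G)=0$.
\end{proposition}
\begin{proof}
The subquotients in Proposition \ref{Filtration} belong to $\cC$. By additivity, we may therefore assume that there is an invertible ideal $\cI$ such that every $G_n$ is finite locally free over $\overline\O=\O/\cI$. By Lemma \ref{Additive}, it suffices to show that $\tau(G(n))=0$ for $n\gg0$.

Put $E=G_n$. By Lemma \ref{Serre}, $E\to C(G(n))$ is a quasi-isomorphism. Both this map and $c_{G(n)}$ are $\overline\O$-linear. So $c_{G(n)}$ defines a class
\[
u\in\Ext^i_{\overline\O}(E,E)=H^i(Z,\sEnd(E)),
\]
where the equality holds because $E$ is locally free over $\overline\O$.

Restriction of scalars to $\O$ is induced by the first arrow in
\[
\sEnd(E)\simeq\bR\sHom_{\overline\O}(E,E)\longrightarrow\bR\sHom_{\O}(E,E)\xrightarrow{\ \tr\ }\O .
\]
Thus $\tau(G(n))$ is the image of $u$ under $H^i$ of this composite. The composite is a morphism in $D(Z)$ between two sheaves placed in degree zero, so it is a homomorphism of $\O$-modules. Its source is killed by $\cI$ and its target is torsion-free. Hence it is zero.
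\end{proof}

Next we treat bundles on the graph of $\rho:Z\to Y$. Let $\cL=I\O=\rho^*\O_Y(1)$.

\begin{lemma}\label{Graph}
Let $\cE$ be a locally free $\O$-module of rank $m$. Then $G=\bigoplus_{n\geq0}\cE\otimes\cL^n$ belongs to $\cC$, and $\tau(G)=m\,\rho^*\eta$.
\end{lemma}
\begin{proof}
Put $B=\bigoplus_{n\geq0}\cL^n$ and $Z_j=\rho^{-1}(D_+(y_j))$. On $Z_j$ we have
\[
B=\O[y]/\bigl(y_l-(a_l/a_j)y_j:0\le l\le s\bigr),
\]
so $B$ and $G$ belong to $\cC$. On the same open set, $C(B)$ is the \v Cech complex of localizations of $\O$ at the sections $a_l/a_j$. One of these sections equals $1$. Hence the unit $\O\to C(B)$ is a quasi-isomorphism.

The composite $\O\to C(B)\to C(B)[i]$ with $c_B$ sends $1$ to the image of the cocycle $c$. The complex $C(B)$ maps naturally, and compatibly with the unit, to the \v Cech resolution of $\O$ for the cover $\{Z_j\}$. There the image of $c$ represents $\rho^*\eta$. So $c_B$ corresponds to $\rho^*\eta:\O\to\O[i]$ in $D(Z)$.

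Finally, $C(G)=\cE\otimes C(B)$, and Proposition \ref{Traces}(c) applies.
\end{proof}

The algebra $\Lambda$ enters only now.

\begin{proof}[Proof of Theorem \ref{General}]
By \eqref{Colimit}, every class in $H^i(Z,\O)$ has the form $\rho^*\eta$, with $Y$ and $\eta$ as above. Fix an idempotent $e\in\Lambda_K$ and a finitely generated left $\Lambda_K$-module $W$. Put
\[
m=\dim_K(eW)=\dim_K(e\Lambda_K\otimes_{\Lambda_K}W).
\]
We must show that $m\rho^*\eta=0$.

\smallskip
\textbf{Step 1.} \emph{We construct a complex $D$ on which $c$ acts.}

Choose a finitely generated right $\Lambda$-submodule $L\subset e\Lambda_K$ and a finitely generated left $\Lambda$-submodule $L'\subset W$, each spanning its ambient space over $K$. Set
\[
\cP=\O L\subset e\Lambda_K,\qquad Q=\bigoplus_{n\geq0}I^nL' .
\]
Then $\cP$ is a finite locally free $\O$-module with an $\O$-linear right action of $\Lambda$. The module $Q$ is a finitely generated graded left $\Lambda[y]$-module, and it is killed by $J$. The map $c_Q:C(Q)\to C(Q)[i]$ is $\Lambda$-linear.

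Let $k\subset R$ be the prime ring, which is $\mathbb Z$ or $\mathbb F_p$. Choose a resolution $\cF_\bullet\to\cP$ by flat right $(\O\otimes_k\Lambda)$-modules. Since $\O$ is flat over $k$, each $\cF_j$ is flat over $\Lambda$. So for every left $\Lambda$-module $H$, the homology of $\cF_\bullet\otimes_\Lambda H$ is $\sTor^\Lambda_\bullet(\cP,H)$, naturally in $H$ and as $\O$-modules. Define
\[
D=\Tot\bigl(\cF_\bullet\otimes_\Lambda C(Q)\bigr),\qquad v=\mathrm{id}\otimes c_Q:D\to D[i],
\]
with the usual sign rule. Here $\O$ acts through $\cF_\bullet$.

\smallskip
\textbf{Step 2.} \emph{The complex $D$ is perfect, and $\tr(v)=0$.}

The bounded complex $C(Q)$ computes the cohomology of a coherent sheaf on $Y$. Its cohomology modules are therefore finitely generated over $R$, and so over $\Lambda$. Since $\Lambda$ is noetherian of finite global dimension, there is a quasi-isomorphism $N\to C(Q)$, where $N$ is a bounded complex of finitely generated projective $\Lambda$-modules. By projectivity, $c_Q$ lifts up to homotopy to a map of complexes $u:N\to N[i]$.

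There are quasi-isomorphisms of complexes of $\O$-modules
\[
D\longleftarrow\Tot(\cF_\bullet\otimes_\Lambda N)\longrightarrow\cP\otimes_\Lambda N .
\]
In $D(Z)$ they identify $v$ with $\mathrm{id}\otimes u$. Each term of $\cP\otimes_\Lambda N$ is a direct summand of a finite sum of copies of $\cP$, so it is finite locally free. Thus $D$ is perfect. As $i>0$, parts (a) and (b) of Proposition \ref{Traces} give $\tr(v)=0$.

\smallskip
\textbf{Step 3.} \emph{We express $\tr(v)$ in terms of $\tau$.}

Put $G^{(j)}=\sTor_j^\Lambda(\cP,Q)$. We claim that $G^{(j)}\in\cC$. Resolve $Q$ by finitely generated graded free $\Lambda[y]$-modules. These are free over $\Lambda$, so tensoring the resolution with $\cP$ over $\Lambda$ computes $G^{(j)}$. The result is a complex of finite locally free graded $\O[y]$-modules, and Lemma \ref{Coherent} shows that its homology is coherent. By functoriality, $J$ kills $G^{(j)}$ because it kills $Q$. This proves the claim.

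Tor commutes with filtered colimits, so
\[
H_j\bigl(\cF_\bullet\otimes_\Lambda C^a(Q)\bigr)=C^a(G^{(j)}).
\]
The \v Cech differential and $c_Q$ are built from localization maps and multiplication by elements of localizations of $T$. Under this identification, they therefore induce the \v Cech differential of $G^{(j)}$ and the map $c_{G^{(j)}}$.

For each $a$, apply the canonical truncation to $\cF_\bullet\otimes_\Lambda C^a(Q)$ that keeps the terms of homological degree greater than $j$ and the cycles of degree $j$. Let $D_j\subset D$ be the total complex of these subcomplexes. The truncation is functorial, so $v(D_j)\subset D_j[i]$. We have $D_0=D$, and there are natural quasi-isomorphisms
\[
D_j/D_{j+1}\longrightarrow C(G^{(j)})[j].
\]
They carry $v$ to $c_{G^{(j)}}$, up to a sign that is $+1$ for $j=0$. If $j$ exceeds the global dimension of $\Lambda$, then $D_j$ is acyclic. No convergence issue arises, because $0\le a\le s$.

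By Lemma \ref{Serre} and descending induction, every $D_j$ is perfect. Repeated use of Proposition \ref{Traces}(d) now gives a finite sum
\begin{equation}\label{Sum}
\tr(v)=\tau(G^{(0)})+\sum_{j>0}\pm\,\tau(G^{(j)}).
\end{equation}

\smallskip
\textbf{Step 4.} \emph{We evaluate the terms of \eqref{Sum}.}

Since $R$ acts centrally, for every $n\geq0$ the sheaf $G^{(j)}_n\otimes_RK$ is constant with value $\Tor_j^{\Lambda_K}(e\Lambda_K,W)$. The module $e\Lambda_K$ is projective, so this value is $eW$ for $j=0$ and is zero for $j>0$. Hence $G^{(j)}$ is torsion for $j>0$, and $\tau(G^{(j)})=0$ by Proposition \ref{Torsion}.

Let $\cE$ be the $\O$-submodule of $eW$ generated by the image of $L\otimes_\Lambda L'$. It is locally free of rank $m$. The image of $G^{(0)}_n=\cP\otimes_\Lambda I^nL'$ in $eW$ is $I^n\cE\cong\cE\otimes\cL^n$. We obtain a surjection in $\cC$
\[
G^{(0)}\longrightarrow\bigoplus_{n\geq0}\cE\otimes\cL^n ,
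\]
whose kernel is torsion. Lemma \ref{Additive}, Proposition \ref{Torsion} and Lemma \ref{Graph} give $\tau(G^{(0)})=m\rho^*\eta$.

Comparing \eqref{Sum} with Step 2, we find that $m\rho^*\eta=0$. This holds for every choice of $e$ and $W$, so $\deg\Lambda$ kills $H^i(Z,\O)$. The final assertion of the theorem follows because $H^0(Z,\O)=R$ when $R$ is normal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
A noncommutative resolution has degree one by Lemma \ref{DegreeOne}. So $R$ is valuatively acyclic by Theorem \ref{General}. Parts (a) and (c) of Proposition \ref{Consequences} give (i) and (ii).
\end{proof}

\section{Further questions}

Corollary \ref{CM} gives Grauert--Riemenschneider vanishing for every strongly $F$-regular variety that locally has a noncommutative resolution. It says nothing about the remaining strongly $F$-regular varieties; see \cite{BKR} for dimension three.

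\begin{question}
Is every $F$-finite strongly $F$-regular domain valuatively acyclic?
\end{question}

The argument above does not use a splitting of $R\to\Lambda$. Remark \ref{Sharp} shows that some extra hypothesis is needed when the degree is not invertible, and a splitting is a natural candidate.

\begin{question}
Let $R$ be normal, and let $\Lambda$ be a finite $R$-algebra of finite global dimension such that $R\to\Lambda$ splits as a map of $R$-modules. Is $R$ valuatively acyclic, whatever the degree of $\Lambda$?
\end{question}

For commutative $\Lambda$, a positive answer would extend the cohomological form of Boutot's theorem for finite extensions to all characteristics.

\begin{thebibliography}{DITV15}

\bibitem[Aus86]{Aus} M.~Auslander, \emph{Isolated singularities and existence of almost split sequences}, Representation theory II, Lecture Notes in Math. 1178, Springer, 1986.

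\bibitem[BKR25]{BKR} J.~Baudin, T.~Kawakami and L.~R\"osler, \emph{On Grauert--Riemenschneider vanishing for Cohen--Macaulay schemes of klt type}, arXiv:2506.21381.

\bibitem[CR11]{CR11} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011).

\bibitem[CR15]{CR15} A.~Chatzistamatiou and K.~R\"ulling, \emph{Vanishing of the higher direct images of the structure sheaf}, Compos. Math. \textbf{151} (2015).

\bibitem[DITV15]{DITV} H.~Dao, O.~Iyama, R.~Takahashi and C.~Vial, \emph{Non-commutative resolutions and Grothendieck groups}, J. Noncommut. Geom. \textbf{9} (2015).

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[Ill71]{Ill} L.~Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

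\bibitem[IY]{IY} C.~Ingalls and T.~Yasuda, \emph{Log centres of noncommutative crepant resolutions are Kawamata log terminal: remarks on a paper of Stafford and Van den Bergh}, preprint.

\bibitem[KS17]{KS} M.~Kerz and F.~Strunk, \emph{On the vanishing of negative homotopy $K$-theory}, J. Pure Appl. Algebra \textbf{221} (2017).

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Leu07]{Leu} G.~J.~Leuschke, \emph{Endomorphism rings of finite global dimension}, Canad. J. Math. \textbf{59} (2007).

\bibitem[LT81]{LT} J.~Lipman and B.~Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c{c}on--Skoda about integral closures of ideals}, Michigan Math. J. \textbf{28} (1981).

\bibitem[RG71]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971).

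\bibitem[\v SV17]{SpV} \v S.~\v Spenko and M.~Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. \textbf{210} (2017).

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[SV08]{SV} J.~T.~Stafford and M.~Van den Bergh, \emph{Noncommutative resolutions and rational singularities}, Michigan Math. J. \textbf{57} (2008).

\bibitem[VdB04]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[ZS60]{ZS} O.~Zariski and P.~Samuel, \emph{Commutative algebra, Vol. II}, Van Nostrand, 1960.

\end{thebibliography}
\end{document}
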